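\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\sn}{\mathsf n}
\newcommand{\sy}{\mathsf y}

\title[Guderley's implosion for stiff gases]{Guderley's implosion for stiff gases: nonlinear stability vs.\ formation of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every adiabatic exponent $\gamma\ge5/3$, in cylindrical and spherical geometry, we prove that Guderley's converging shock is asymptotically stable under small radial $C^1$ perturbations and a small counterpressure. No spectral hypothesis is made. Stability was known for spherical shocks with $1<\gamma\le 5/3$. The new range includes the gases for which the sonic point is a node, and we show that the competing profiles which enter the node along its slow direction are destroyed by gradient blowup.
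\end{abstract}

\maketitle

\section{Introduction}

A small perturbation of a solution with one shock may decay, or it may steepen into a second shock. For detonations, Blochas and Wheeler \cite{BW} traced this alternative to the outgoing characteristics. Signals that run into the shock are damped in a suitable weighted norm, and they control the outgoing signals through boundary terms. If the outgoing signals are damped too, as in Majda's model, a weak heat release gives stability. If one of them is undamped and genuinely nonlinear, as in the ZND model, the Riccati mechanism of John \cite{J} produces a singularity.

We apply this idea to an imploding shock, whose collapse takes infinite time in similarity variables. The outgoing acoustic wave is genuinely nonlinear, but it leaves through a sonic line in bounded time and cannot return. The incoming wave is damped, because its characteristics spread away from that line. There is no small parameter like the heat release, so the main task is to prove that the feedback between these waves has gain less than one.

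\subsection{The Euler equations and Guderley's shock}
Let $m=1$ (cylindrical symmetry) or $m=2$ (spherical symmetry), and consider
\begin{equation}\label{euler}
\begin{gathered}
\rho_t+u\rho_r+\rho\Big(u_r+\frac{mu}r\Big)=0,\qquad u_t+uu_r+\frac{p_r}\rho=0,\\
(\partial_t+u\partial_r)(p\rho^{-\gamma})=0,
\end{gathered}
\end{equation}
with sound speed $c=\sqrt{\gamma p/\rho}$. A shock $r=R(t)$ converges into the state $(\rho,u,p)=(1,0,p_0)$, where $p_0\ge0$. With $\mu=\gamma p_0/\dot R^2$, the state just behind it is
\begin{equation}\label{RH}
\rho=\frac{\gamma+1}{\gamma-1+2\mu},\qquad u=\frac{2(1-\mu)}{\gamma+1}\dot R,\qquad
p=\frac{2\dot R^2}{\gamma+1}\Big(1-\frac{\gamma-1}{2\gamma}\mu\Big).
\end{equation}
For $p_0=0$, Guderley \cite{G} found solutions of the form
\begin{equation}\label{ansatz}
\dot R=-R^{1-\lambda},\qquad (\rho,u,c)=\big(\bar\rho(x),\,\dot R\,xV(x),\,|\dot R|\,xC(x)\big),\qquad x=r/R(t).
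\end{equation}
At $x=1$ we have $V+C>1$. A point $x_s$ where $V+C=1$ is called sonic, and the curve $r=x_sR(t)$ is then a characteristic.

\begin{definition}\label{def}
A \emph{Guderley profile} on $[1,x_*]$ is a smooth solution \eqref{ansatz} of \eqref{euler}--\eqref{RH} with $\bar\rho,C>0$ such that, for some $x_s\in(1,x_*)$, we have $V+C>1$ on $[1,x_s)$ and $V+C<1$ on $(x_s,x_*]$, and $V,C$ are positive and nonincreasing on $[1,x_s]$. We write $(\bar\rho,\bar u,\bar p)$ for its values when $R=1$.
\end{definition}

Jang, Liu and Schrecker \cite{JLS} proved that for $1<\gamma\le3$ and $m=1,2$ there is an analytic solution on $[1,\infty)$, with one sonic point, along which $V$ and $C$ decrease to zero. It is a Guderley profile for every $x_*>x_s$. Cialdea, Shkoller and Vicol \cite{CSV} showed that it can arise from shock-free data.

The study of radial stability began with the linear analysis of Morawetz \cite{Mo}; see also \cite{GBB,CZP} for asymptotic and numerical work. The closest result to ours is the recent theorem of Cialdea \cite{Ci}. It gives nonlinear radial stability for $m=2$ and $1<\gamma\le5/3$, and allows a small counterpressure.

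For stiffer gases there is a further difficulty. According to the phase plane studies \cite{BK,La}, the sonic point changes from a saddle to a node near $\gamma=1.9$. A whole interval of exponents $\lambda$ then yields self-similar shocks, generally of finite smoothness at the sonic point. The conjecture that the dynamics selects the analytic solution entering along the fast direction of the node is usually attributed to Gelfand.

\subsection{Local existence theory}
We solve \eqref{euler}--\eqref{RH} in the region $R(t)\le r\le x_*R(t)$, with $R(0)=1$. Near a Guderley profile all three characteristics leave through the outer boundary. No condition is needed there, and the flow farther out has no influence on the implosion. At the front one characteristic arrives and two depart. The states \eqref{RH} form a curve parametrized by $\dot R$, along which $dp-\rho c\,du\ne0$.

We use the following classical facts about this free boundary problem \cite{LY}. Data of class $C^2$, compatible with \eqref{RH} to second order, generate a unique $C^2$ solution. It continues as long as its $C^1$ norm stays bounded, $R,\rho,p$ stay bounded below, and the boundary inequalities just described hold uniformly. Uniqueness holds already for $C^1$ solutions, whose first derivatives satisfy the differentiated equations along characteristics.

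\subsection{Main results}
Our first result is the stability theorem.

\begin{theorem}\label{main}
Let $\gamma\ge5/3$ and $m\in\{1,2\}$, and fix any Guderley profile on $[1,x_*]$. There are $\sigma_0,\nu_0>0$ with the following property. For compatible $C^2$ data with
\[
\sigma:=\|(\rho,u,p)(0,\cdot)-(\bar\rho,\bar u,\bar p)\|_{C^1[1,x_*]}+p_0\le\sigma_0,
\]
the solution is $C^2$ behind the front up to a finite time $t_*$ at which $R(t)\to0$, and
\begin{equation}\label{decay}
\Big\|\Big(\rho,\frac u{|\dot R|},\frac p{\dot R^2}\Big)(t,R(t)\,\cdot)-(\bar\rho,\bar u,\bar p)\Big\|_{C^1[1,x_*]}\lesssim\sigma R(t)^{\nu_0}.
\end{equation}
Moreover there is a constant $A$, with $|A-1|+|t_*-1/\lambda|\lesssim\sigma$, such that
\[
R(t)^\lambda=\lambda A\,(t_*-t)\big(1+\cO(\sigma R(t)^{\nu_0})\big).
\]
\end{theorem}

For $5/3\le\gamma\le3$ this covers every solution constructed in \cite{JLS}, with $x_*$ arbitrarily large. For larger $\gamma$ we construct the part of the profile that the theorem needs.

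\begin{proposition}\label{exist}
For every $\gamma\ge5/3$ and $m\in\{1,2\}$ there is an analytic Guderley profile on some interval $[1,x_*]$.
\end{proposition}

Together with \cite{Ci}, these results give radial stability of the spherical implosion for every $\gamma>1$.

Our second result goes the other way. At a sonic point, the incoming wave gradient $X$ defined in \eqref{defX} must equal one of two values $X_-\le X_+$. At a node, $X_-$ corresponds to the fast direction and $X_+$ to the slow one. We shall see that Guderley profiles have $X=X_-<X_+$.

\begin{theorem}\label{blow}
Consider any $C^1$ solution \eqref{ansatz} with a sonic point $x_s$. Take continuous, piecewise $C^1$ data which agree with it on $[1,x_s]$, for which only the incoming wave gradient jumps at $x_s$, and for which $X(x_s^+)>X_+$. Then the solution behind the front cannot remain continuous and piecewise $C^1$ until the collapse. In particular, a self-similar shock with $X(x_s)=X_+$ is destroyed by perturbations of arbitrarily small Lipschitz norm.
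\end{theorem}

Theorems \ref{main} and \ref{blow} together give a local form of Gelfand's selection principle.

\subsection{Discussion and open problems}
The decomposition of the gradient into characteristic amplitudes is John's \cite{J}, and related variables are used in \cite{CSV}. The scheme of damping the incoming wave and estimating the outgoing ones from the boundary follows \cite{BW}. The mechanism of Theorem \ref{blow} is not new: see Ori and Piran \cite{OP} and, for smooth implosions, \cite{CRS}.

Two choices make the gain small. First, $X$ is a multiple of $p_t-\rho cu_t$, the quantity neglected in the Chester--Chisnell--Whitham approximation \cite{Ch,Wh}. Second, we compare the solution with the profile at points having the same ratio of mean enclosed density to local density. This comparison is blind to time translation and scaling, so no modulation is needed. The gain is then bounded by elementary interval estimates, recorded in two tables. No differential equation is integrated numerically.

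We do not prove uniqueness of the profile. For $\gamma>3$ we construct it only slightly beyond the sonic point. Cylindrical shocks with $\gamma<5/3$ are not treated. Nonradial perturbations are outside our scope, and linear analysis indicates that they grow \cite{GBB}.

\section{Stability for Guderley's shock}

\subsection{Characteristic variables}
Put $\e=1/\gamma\in(0,3/5]$, $\al=1-\e$, $k=1/m$, and
\begin{gather*}
D=\frac rm\partial_r,\qquad T=\frac r{mc}(\partial_t+u\partial_r),\qquad
\pi=\tfrac12\ln p,\qquad \varsigma=\tfrac12\ln(p\rho^{-\gamma}),\\
M=-\frac uc,\qquad N=\frac{\gamma M}2,\qquad \theta=\frac1{1+M},\qquad
P=D\pi,\qquad U=-\frac{\gamma Du}{2c},\qquad S=D\varsigma .
\end{gather*}
Thus $M=2\e N$. Write $\kappa=D\ln c=\al P+\e S$ and $G=kN-U$. The Euler equations read
\[
T\pi=U+N,\qquad Tu=-2\e cP,\qquad T\varsigma=0 .
\]
Since $[T,D]=-2\e GD-(k-\kappa)T$, they imply
\begin{equation}\label{grad}
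\begin{gathered}
TN=P-\al N(U+N),\qquad DN=U-N\kappa,\qquad TS=-2\e GS,\\
TP=DU+U-kN-2\e GP-(k-\kappa)U,\\
TU=DP+\kappa P-2\e GU-(k-\kappa)P-\al U(U+N).
\end{gathered}
\end{equation}
The incoming and outgoing gradients $I=P+U$ and $O=P-U$ are transported by $T-D$ and $T+D$ respectively. We set
\begin{equation}\label{defX}
X=I+N\theta,\qquad W=N-O,\qquad Q=W+MO=(1-M)W+MN,\qquad s=-\e S .
\end{equation}
Add the last two equations of \eqref{grad}, and use $\partial_N(N\theta)=\theta^2$. This gives $(T-D)X=F(X,W,S,N)$, where
\begin{equation}\label{F}
\begin{gathered}
F=\frac{1+\e}2X^2-BX-\frac{\theta^2}2(1-\al NM)Q+\frac s2\big(W+NM\theta^2(1-M)\big),\\
B=\big(k-\tfrac12\big)(1+M)+\e N\big(3-\theta(2N-1)\big)+\frac{3-5\e}2W+\frac32s .
\end{gathered}
\end{equation}

Let $a(t,r)$ be the radius of a ball of unit density with the same mass as the ball of radius $r$. Then $Ta=0$, and $a=r$ on the front. In the region $u<0$, define
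\[
J=\frac{a^{m+1}}{\rho\,r^{m+1}},\qquad K=\frac{1-J}{2\e},\qquad C=\frac KN,\qquad \xi=\frac JC,\qquad \eta=-JS .
\]
Then $C(\xi+M)=1$, $D\ln a=k/J$, and
\begin{equation}\label{K}
TK=-JG,\qquad DK=J(P-S)-(1+k)K,\qquad T\eta=0 .
\end{equation}
The field $Z=C(T-\xi D)$ satisfies $Z\ln a=Z\ln r=-k$. It is therefore tangent to the front. Also $Z\varsigma=\eta$.

Let $\delta=(\lambda-1)/m$, and measure the departure from self-similarity by
\begin{equation}\label{XY}
\begin{aligned}
\cX&=(Z\pi-\delta)+N\big(Z\ln|u|-\delta\big)=(C-J)X+N\theta-\delta(1+N),\\
\cY&=(Z\pi-\delta)-N\big(Z\ln|u|-\delta\big)=K-(C+J)O-\delta(1-N).
\end{aligned}
\end{equation}
We also write $\hat\eta=\eta-\delta$, $\omega=O/N$ and $h=-U/N$.

\begin{lemma}\label{outgoing}
We have $(T+D)\cY=b_1\cX+b_2\cY+b_3\hat\eta$, where $b_3=1-\omega+Mh$ and
\begin{gather*}
2b_1=\omega\big(2-(1+\e)N\big)-1+\al N-s,\\
2b_2=-1+\al N(2\theta-1)-2\al X-(1+\e)O+s .
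\end{gather*}
\end{lemma}

\begin{proof}
In the coordinates $(-\ln a,\ln(a/r))$, the fields $Z$ and $T$ are $k$ and $kM$ times the coordinate fields. Since $D=T/\xi-Z/J$, it follows that
\[
[Z,T+D]=\big(Z\ln N+\xi^{-1}Z\ln K\big)T-(Z\ln J)D .
\]
Put $p_1=Z\pi-\delta=(\cX+\cY)/2$ and $u_1=Z\ln|u|-\delta=(\cX-\cY)/(2N)$. Then
\[
Z\ln N=u_1-\al p_1-\e\hat\eta,\qquad Z\ln J=-2\e(p_1-\hat\eta),\qquad \xi^{-1}Z\ln K=(p_1-\hat\eta)/N .
\]
Applying $Z$ to the identity $(T+D)\pi-N(T+D)\ln|u|=N$ gives
\[
(T+D)\cY=-u_1(T+D)N+2P\,Z\ln N-(p_1-\hat\eta)(1-\omega+2\e O).
\]
Finally $(T+D)N=(1-\al N)I+Ns-\al N^2$. Collecting terms proves the lemma.
\end{proof}

\subsection{Bounds on the wave}
We use the coordinates $\tau=-m\ln R$ and $z=m\ln(r/R)$, and a prime denotes $D=\partial_z$. On a profile we have $Z=\partial_\tau$ and $J=1-V$, and $C$ is the function in \eqref{ansatz}. The Euler equations reduce to $\cX=\cY=\hat\eta=0$, which determine $I,O,S$ in terms of $(\xi,N)$, together with
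\begin{equation}\label{ode}
N'=U-N\kappa,\qquad \xi'=\xi(k-\kappa)+2\e G .
\end{equation}
The density is recovered by quadrature. At the front,
\[
\xi=\xi_0=\sqrt{\al/2},\qquad N=N_0=1/(2\xi_0),\qquad \xi_0=\al N_0 .
\]
At the sonic point $z_s$ we have $\xi=1$, and we write $N_s$ for the value of $N$. There $\cX=0$ gives
\begin{equation}\label{delta}
1/\delta=1+2\e+2\e N_s+1/N_s .
\end{equation}

Define $\beta$ by $X=-\delta\beta\theta(\xi+M)$. The relations $\cX=\cY=\hat\eta=0$ become
\begin{gather}
(1-\xi)\beta=N/\delta-(1+M)(1+N)=(1-MN_s)(N-N_s)/N_s,\label{beta}\\
\frac U\delta=-N-\frac{1+NM+\beta}{1+\xi},\qquad \frac P\delta=-1+\frac{1+NM-\xi\beta}{1+\xi},\qquad \frac S\delta=-1-\frac M\xi .\notag
\end{gather}
Let $E=N'+N(k-\kappa)$, so that $(N(\xi+M))'=(\xi+M)E$ and $(N\xi)'=\xi E+MG$. Substitution gives
\begin{equation}\label{NE}
\begin{aligned}
-\frac{N'}\delta&=\frac{(1+NM)(1+\al N)+\beta(1-\al N\xi)}{1+\xi}-\frac{\e NM}\xi,\\
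\frac E\delta&=\frac{kN}\delta+N+\frac{2\e NM}\xi-\frac{(1+NM)(1+2\al N)+\beta(1-2\al N\xi)}{1+\xi}.
\end{aligned}
\end{equation}

\begin{lemma}\label{apriori}
On $[0,z_s]$, every Guderley profile satisfies $N'<0$, $(N(\xi+M))'>0$, $G>0$ and $\xi'>0$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set where $\xi_0\le\xi\le1$, $N\le N_0$ and $2N\xi\ge1$. On it $\al N\le\xi_0$ and $NM\le\e/\al\le3/2$.

\emph{Step 1: two inequalities on $\mathcal R$.} Since $\al N\xi\ge\xi_0^2$, we have $\xi(1+\al N)\ge\xi_0(1+\xi)$. Also $0<\xi(1-\al N\xi)/(1+\xi)\le0.4$ and $\xi_0\ge0.447$. Hence
\begin{equation}\label{in1}
-\xi N'/\delta\ge0.447-0.153\,NM-0.4\max(-\beta,0).
\end{equation}
Next, $(1+2\al N)/(1+\xi)$ is at most $(2-\e)N$, and also at most $\sqrt2$. In \eqref{NE}, use the second bound for the part multiplied by $NM$ and the first bound for the rest. Use also $k\ge1/2$, \eqref{beta}, and $N(\sqrt2-\frac12-2\e)\le0.65$. The result is
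\begin{equation}\label{in2}
\frac E\delta\ge E_0+\beta\psi,\qquad E_0=\frac{1-N}2+0.35M,\qquad \psi=\frac{1-\xi}2+\frac{2\al N\xi-1}{1+\xi}.
\end{equation}
We have $E_0>0$, and $E_0\ge0.33$ if $\e\ge1/2$.

We claim that on $\mathcal R$
\begin{equation}\label{claim}
N'<0\ \text{ and }\ E>0\quad\text{if}\quad 0\le\beta\le\frac{1-\e N}\xi,\quad\text{or if}\quad \e>\tfrac12,\ \ -0.38\le\beta\le0 .
\end{equation}
The sign of $N'$ follows from \eqref{in1}. In the first case $\psi\ge\frac{1-\xi}2-\frac\e{1+\xi}\ge-0.52\,\e\xi$. Hence $E/\delta\ge\frac{1-N}2+\e(0.7N-0.52)$, which is positive for $\frac12\le N\le N_0$. In the second case $\psi\le\frac{1-\xi}2\le0.28$, so $E/\delta\ge0.33-0.11$.

If $\beta\ge0$, then $G\ge\delta\beta/(1+\xi)$ and \eqref{in2} give, with no upper bound on $\beta$,
\begin{equation}\label{in3}
\frac{(N\xi)'}\delta\ge\xi E_0+\beta\,\frac{M-\xi+2\al N\xi^2}{1+\xi}>0,
\end{equation}
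because $M-\xi+2\al N\xi^2\ge M-\e\xi\ge0$.

\emph{Step 2: the profile stays in $\mathcal R$.} The monotonicity of $V$ and $C$ says that $G\ge0$, that $N/\xi$ is nonincreasing, and that $\xi+M$ is nondecreasing. Thus $N_s\le N/\xi$ and $2\e(N-N_s)\le1-\xi$. By \eqref{beta}, $\beta$ can be negative in $\mathcal R$ in only two ways:
\begin{itemize}
\item $N<N_s$ and $MN_s<1$. Then $\beta\ge-(1-NM)$.
\item $N>N_s$ and $MN_s>1$. Then $\e>\frac12$ and $\beta\ge-(N-1/M)\ge-0.38$.
\end{itemize}
In all cases \eqref{in1} gives $N'<0$.

At a point where $2N\xi=1$ we also have $(N\xi)'>0$. For $\beta\ge0$ this is \eqref{in3}. For $-1\le\beta<0$ we have $\psi\le\frac{1-\xi}2$ and $N-\xi\le N-\al N=M/2$. Hence $E/\delta\ge\frac{\xi-N}2+0.35M>0$. The profile starts in $\mathcal R$ and so cannot leave it.

\emph{Step 3.} Now $N$ decreases, so only the second way remains. By \eqref{claim} and \eqref{in3}, $N\xi$ increases. Thus $N_s\ge N\xi\ge1/2$, and \eqref{beta} gives $\beta\le(1-\e N)/\xi$. By \eqref{claim}, $E>0$ everywhere. Finally $U<0$ gives $G>0$, and $N(k-\kappa)=E-N'>0$ gives $\xi'>0$.
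\end{proof}

The next bounds use only \eqref{delta}, the algebraic relations above, and the facts that $N$ decreases and $N(\xi+M)$ increases. Put $\Delta=\delta(\xi+M)$.
\begin{enumerate}
\item[(a)] We have $N(\xi+M)\ge(1+\e)/(2\al)$ and $2N\xi\ge1$. Since $\xi\le1$, this gives $N\ge(1+\e+\e^3)/2$, and so $\al N\ge(1-\e^2+\e^3-\e^4)/2$.
\item[(b)] By \eqref{delta}, $1/\delta\le3(1+\e)$. Also $1/\delta\ge1+2\e+2N_0$ if $\e\le\frac12$, and $1/\delta\ge4$ if $\e\ge\frac12$.
\item[(c)] Since $N(\xi+M)\le N_s(1+M)$, \eqref{beta} gives $X=-\delta\theta(1-MN_s)\chi$ with $0\le\chi\le1$.
\item[(d)] We have $s=\e\delta(1+M/\xi)$, where $M\le M/\xi\le2\e/\al$.
\item[(e)] We have $\Delta\le N/(1+N)$ and $W=(\xi N+\Delta(1-N))/(1+\xi)$. For $N\le1$, and any lower bound $\delta_-\le\frac13$ of $\delta$,
\[
\frac{1+\delta_-}4\le\frac{N+\delta_-(1-N)}{1+2N}\le W\le\frac N{1+N}.
\]
For $N\ge1$ we have $\frac13-\frac{(N-1)\Delta}{1+\xi}\le W\le\frac N2$.
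\item[(f)] We have $\omega=1-W/N\ge\min(\frac N{1+N},\frac12)$ and $2h=\theta+\omega-X/N$.
\end{enumerate}
Evaluating these on six intervals of $\e$, and rounding outward, gives Table \ref{t1}. It holds for both values of $m$.

\begin{table}[ht]\footnotesize
\caption{Enclosures of the profile on $[0,z_s]$.}\label{t1}
\begin{tabular}{c|cccccc}
$\e$&$(0,.1]$&$[.1,.2]$&$[.2,.3]$&$[.3,.4]$&$[.4,.5]$&$[.5,.6]$\\\hline
$\xi\ge$&.670&.632&.591&.547&.5&.447\\
$N$&$[.5,.746]$&$[.55,.791]$&$[.604,.846]$&$[.663,.913]$&$[.732,1]$&$[.812,1.119]$\\
$M$&$[0,.150]$&$[.110,.317]$&$[.241,.508]$&$[.398,.731]$&$[.585,1]$&$[.812,1.342]$\\
$\al N$&$[.495,.708]$&$[.483,.671]$&$[.464,.633]$&$[.439,.592]$&$[.406,.548]$&$[.363,.5]$\\
$\delta$&$[.303,.415]$&$[.277,.372]$&$[.256,.336]$&$[.238,.304]$&$[.222,.276]$&$[.208,.25]$\\
$X$&$[-.415,0]$&$[-.315,0]$&$[-.232,0]$&$[-.161,0]$&$[-.1,0]$&$[-.048,.069]$\\
$s$&$[0,.051]$&$[.030,.112]$&$[.063,.188]$&$[.099,.284]$&$[.140,.414]$&$[.188,.6]$\\
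$W$&$[.325,.428]$&$[.319,.442]$&$[.314,.459]$&$[.309,.478]$&$[.305,.5]$&$[.289,.56]$\\
$\omega$&$[.333,.565]$&$[.354,.597]$&$[.376,.629]$&$[.398,.662]$&$[.422,.695]$&$[.448,.742]$\\
$h$&$[.601,1.198]$&$[.556,1.036]$&$[.519,.910]$&$[.487,.811]$&$[.461,.732]$&$[.394,.677]$
\end{tabular}
\end{table}

Since $2P=X+NM\theta-W$ and $\xi\le1$, \eqref{ode} gives
\[
\xi'\ge\Big(k+\e\delta+\frac{\al(W-X)}2\Big)\xi+\Big(k+\e\delta+\frac{\theta(1-\al N)+\omega-X/N}2\Big)M .
\]
In every column of Table \ref{t1} this yields
\begin{equation}\label{xi}
\xi'\ge0.64\,\xi+0.77M+\big(k-\tfrac12\big)(\xi+M).
\end{equation}
On functions of $z$ we have $T=\xi D$. A particle therefore crosses the layer $[0,z_s]$ in $T$-time $L=\int_0^{z_s}dz/\xi$. Using $\xi M\ge\e$ and $\arctan y\le y$,
\begin{equation}\label{L}
L\le\int_{\xi_0}^1\frac{d\xi}{0.64\,\xi^2+0.77\e}\le\frac{1-\xi_0}{0.64\,\xi_0+0.77\e}.
\end{equation}
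The last expression increases with $\e$. An outgoing characteristic crosses the layer in $(T+D)$-time at most $L/2$, since $\xi+1\ge2\xi$.

\subsection{Perturbations}
On the profile $K'=-CG<0$, so every profile quantity $f$ is a function $\bar f(K)$. For a perturbed solution we set $\hat f=f-\bar f(K)$, where $K$ is the value for the \emph{perturbed} solution. The basic unknowns are $(\hat X,\hat N,\cY,\hat\eta)$. The sign $\simeq$ means equality up to terms quadratic in these four, and coefficients are evaluated on the profile at $K$.

From \eqref{XY},
\begin{equation}\label{alg}
\begin{gathered}
\hat S=-\frac{\hat\eta}J,\qquad \hat O\simeq O_N\hat N-\frac{\cY}{C+J},\qquad \hat W=\hat N-\hat O,\qquad \cX\simeq(C-J)\hat X+\cX_N\hat N,\\
O_N=\frac{\omega+\Delta}{1+\xi},\qquad \cX_N=\theta^2-\delta-\frac X{N(\xi+M)} .
\end{gathered}
\end{equation}
Introduce the profile quantities
\[
\varrho=-\xi N'/G>0,\qquad \Gamma=\xi X'/G .
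\]
We have $T\hat N=TN-\bar N_K\,TK$ and $J\bar N_K=\varrho$. By \eqref{grad} and \eqref{K},
\[
T\hat N\simeq\tfrac12(1-\al N-\varrho)\hat I+\tfrac12(1+\al N+\varrho)\hat O+\big(k\varrho-\al N(2-h)\big)\hat N .
\]
Since $\hat I\simeq\hat X-\theta^2\hat N$, this becomes
\begin{equation}\label{eqN}
T\hat N\simeq a_1\hat X+a_2\hat N-(1-a_1)\frac\cY{C+J},
\end{equation}
where
\[
a_1=\frac{1-\al N-\varrho}2=\frac{\omega+k-(1+k)\al N}{2(k+h)},\qquad
a_2=k\varrho-\al N(2-h)+O_N-a_1(\theta^2+O_N).
\]
The second form of $a_1$ comes from $\varrho G=-TN$.

In the same way, $(T-D)K=(1+k)K-J(kN+O-S)$ gives
\begin{equation}\label{eqX}
(T-D)\hat X\simeq-d\hat X+F_W\hat W+F_S\hat S+F_N\hat N-\Gamma(k\hat N+\hat O-\hat S).
\end{equation}
Here $d=-F_X=B-(1+\e)X$, and by \eqref{F}
\begin{align*}
F_W&=-\tfrac12\theta^2(1-\al NM)(1-M)+\tfrac12s-\tfrac12(3-5\e)X,\\
F_S&=-\tfrac12\e\big(W+NM\theta^2(1-M)-3X\big),\\
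F_N&=\e\theta^2\big[2\theta(1+\al N)Q-(1-\al NM)(N+O)\big]+\tfrac12s\big[\theta^3(1+5M)-1\big]\\
&\qquad+\e X\big[2(1+\e)N\theta(1+\theta)-3-2k\big].
\end{align*}
No derivative of the perturbation appears on the right of \eqref{eqN} or \eqref{eqX}.

\subsection{Boundary terms}
On the front, $Z=d/d\tau$. Let $\zeta=d\ln|\dot R|/d\tau$, so that $d\mu/d\tau=-2\zeta\mu$. Differentiating \eqref{RH} shows that each of $Z\pi$, $Z\ln|u|$ and $\eta$ equals $\zeta(1+\cO(\mu))$. Hence, for bounded $\zeta$,
\[
\hat N=\cO(\mu),\qquad \cX=(1+N)\hat\eta+\cO(\mu),\qquad \cY=(1-N)\hat\eta+\cO(\mu)
\]
on the front. Define
\[
\ell_0=\frac{\xi_0}{1+\xi_0},\qquad \eta_0=\frac{\ell_0}{1+N_0},\qquad s_0=\frac{1-\xi_0}{\xi_0+1/2},\qquad j=\sup_{[0,z_s]}\frac{\xi+M}{1+\xi}.
\]
On $[0,z_s]$ the profile satisfies $0\le C-J\le\ell_0$, with equality on the right at the front. It also satisfies $\eta_0/J\le s_0$ and $1/(C+J)\le j$. By \eqref{alg}, up to quadratic terms and $\cO(\mu)$,
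\begin{equation}\label{bc}
|\hat\eta|\le\eta_0|\hat X|,\qquad |\cY|\le|1-N_0|\,\eta_0|\hat X|,\qquad \hat N=0\qquad\text{on the front.}
\end{equation}

\subsection{Estimates of the gain}
The next proposition is the core of the proof.

\begin{proposition}\label{gain}
There are $\sn,\sy>0$ such that
\begin{gather}
j\,e^{\max(b_2,0)L/2}\Big[|1-N_0|\eta_0+\frac L2\big(|b_1|(\ell_0+|\cX_N|\sn)+b_3\eta_0\big)\Big]<\sy,\label{g1}\\
\big(|a_1|+(1-a_1)\sy\big)\int_0^Le^{a_2l}\,dl<\sn,\label{g2}\\
|F_N|\sn+|F_W|\big((1-O_N)\sn+\sy\big)+|F_S|s_0+|\Gamma|\big(s_0+(O_N+k)\sn+\sy\big)<\inf d .\label{g3}
\end{gather}
On the left, each coefficient is replaced by its supremum over $[0,z_s]$.
\end{proposition}

\begin{table}[ht]\footnotesize
\caption{Bounds on the coefficients for $m=2$.}\label{t2}
\begin{tabular}{c|cccccc}
$\e$&$(0,.1]$&$[.1,.2]$&$[.2,.3]$&$[.3,.4]$&$[.4,.5]$&$[.5,.6]$\\\hline
$d\ge$&.487&.579&.70&.85&1.05&1.18\\
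$|F_W|\le$&.50&.33&.26&.24&.26&.35\\
$|F_S|\le$&.089&.149&.190&.216&.232&.254\\
$|F_N|\le$&.20&.33&.41&.43&.42&.42\\
$O_N\le$&.60&.64&.69&.74&.80&.88\\
$a_1\in$&$[-.11,.15]$&$[-.08,.18]$&$[-.04,.22]$&$[0,.26]$&$[0,.30]$&$[0,.32]$\\
$\varrho\le$&.51&.48&.44&.41&.38&.34\\
$a_2\le$&.64&.54&.46&.43&.48&.57\\
$|b_1|\le$&.28&.24&.20&.28&.40&.58\\
$b_2\le$&.22&.01&0&0&0&0\\
$b_3\le$&.85&.98&1.09&1.20&1.31&1.47\\
$|\cX_N|\le$&1.53&1.06&.71&.45&.27&.13\\
$L\le$&.66&.66&.67&.69&.71&.74\\
$\ell_0\le$&.415&.402&.388&.372&.354&.334\\
$\eta_0\le$&.243&.231&.217&.202&.186&.167\\
$|1-N_0|\le$&.293&.255&.210&.155&.088&.119\\
$s_0\le$&.282&.325&.375&.432&.5&.584\\
$j\le$&.575&.659&.754&.866&1&1.237\\
$|\Gamma|\le$&.33&.30&.29&.27&.27&.32\\\hline
$\sn$&.25&.26&.28&.33&.40&.53\\
$\sy$&.135&.125&.125&.145&.170&.250\\
left side of \eqref{g3} $\le$&.47&.47&.52&.60&.73&1.10
\end{tabular}
\end{table}

\begin{proof}
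First let $m=2$, so $k=1/2$.

\emph{Step 1: the algebraic coefficients.} The rows of Table \ref{t2} above $|\Gamma|$ follow by inserting Table \ref{t1} and the earlier rows into the displayed formulas. Each factor is bounded separately, with the following precautions.
\begin{itemize}
\item For $d$, write $B=\frac32W+\e[N(3-\theta(2N-1))-\frac52W]+\frac32s$. This increases with $W$, and the bracket is positive. So we take the smallest values of $W$ and $\e$.
\item We use $\al NM\le\e$, $M\theta^2(1-M)\le\frac18$, and $O=N\omega=N-W$.
\item In $F_N$, the function $\theta^3(1+5M)$ increases for $M\le\frac15$ and then decreases. The last bracket lies in $[\theta-3,0]$, because $(1+\e)N\theta\ge\frac12$.
\item The quantities $Q$ and $\varrho=1-\al N-2a_1$ are monotone in each of their arguments $(M,W,N)$ and $(\al N,\omega,h)$. They are evaluated at the vertices of the box.
\item We use $a_1\le(1-\al N)/2$, (a) for $\cX_N$, (e) for $\Delta$, and \eqref{L} for $L$.
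\end{itemize}
In every column we also have $O_N\ge\omega/2+\delta\xi/(1+\xi)\ge0.28$.

\emph{Step 2: the coefficient $\Gamma$.} Let $g=G/\xi$, so that $X'=g\Gamma$. On the profile $N'=-\varrho g$ and $S'=2sg$. Differentiating $\cY=0$ gives
\[
O'=O_NN'-\frac{QG}{N(1+\xi)}<0 .
\]
Now differentiate $(\xi-1)X'=F$ and divide by $g$:
\begin{equation}\label{Gam}
(\xi-1)\Gamma'+\Big(\xi'+d-(1-\xi)\frac{g'}g\Big)\Gamma=R_1,
\end{equation}
where
\[
R_1=F_W\Big[\frac{\xi Q}{N(1+\xi)}-\varrho(1-O_N)\Big]+2sF_S-\varrho F_N .
\]
The bracket is a difference of two positive numbers. Its modulus is therefore at most the larger of $\frac12(1-(1-M)\omega)$ and $0.72\varrho$. With \eqref{xi}, we find that $\Gamma_*=\sup|R_1|/\inf(\xi'+d)$ obeys the bounds in the row $|\Gamma|$.

We claim that $|\Gamma|\le\Gamma_*$. At $z_s$ this is immediate from \eqref{Gam}. Next,
\[
G'=(k+\tfrac12\theta^2)N'+\tfrac12O'-\tfrac12X'\le-\tfrac12g\Gamma .
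\]
So $g'/g\le-(\xi'+\Gamma/2)/\xi$, which is negative when $|\Gamma|\le0.8$, by \eqref{xi}. Suppose $|\Gamma|$ takes a value in $(\Gamma_*,0.8)$, and let $z<z_s$ be the last point where it takes that value. There $(\xi-1)|\Gamma|'\ge0$. Then \eqref{Gam} gives $(\xi'+d)|\Gamma|\le|R_1|$, a contradiction.

\emph{Step 3.} Take $\sn,\sy$ from Table \ref{t2}. Column by column, the left sides of \eqref{g1} are at most
\[
.133,\quad .1245,\quad .1245,\quad .144,\quad .1695,\quad .245,
\]
and those of \eqref{g2} are at most
\[
.247,\quad .251,\quad .276,\quad .327,\quad .399,\quad .526 .
\]
Comparing the last row of the table with the first proves \eqref{g3}.

\emph{Step 4: the case $m=1$.} We keep the same $\sn,\sy$. The formulas for $F_W$, $F_S$, $O_N$, $\cX_N$ and the $b_i$ do not contain $k$. By \eqref{xi}, the bound for $L$ is multiplied by at most $0.61$. Thus \eqref{g1} still holds.

For given $(\xi,N,X,\delta)$, raising $k$ increases $G$ and decreases $\varrho$. So the upper bound for $\varrho$ and the lower bound for $a_1$ persist. We still have $a_1\le(1-\al N)/2$, and the bound for $a_2$ grows by at most half the bound for $\varrho$. The left side of \eqref{g2} is then below $0.21$ in the first four columns, and below $0.31$ in the last two.

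Finally, $F_N$ changes by $\e|X|\le0.07$, while $d$ grows by at least $1/2$. The bound for $\Gamma$ persists, and the left side of \eqref{g3} grows by less than $0.13$.
\end{proof}

\subsection{Nonlinear stability}
\begin{proof}[Proof of Theorem \ref{main}]
Let $z_*=m\ln x_*$. Choose $z_1\in(z_s,z_*)$ so close to $z_s$ that \eqref{g1}--\eqref{g3} remain true when all bounds and crossing times are taken over a slightly larger interval than $[0,z_1]$. Let $\nu\in(0,\delta)$ be small. On a time interval $[0,\tau_1]$, let $\mathsf X,\mathsf N,\mathsf Y,\mathsf H$ be the suprema over $0\le z\le z_1$ of
\[
e^{\nu\tau}|\hat X|,\qquad e^{\nu\tau}|\hat N|,\qquad e^{\nu\tau}\frac{|\cY|}{C+J},\qquad e^{\nu\tau}|\hat\eta| ,
\]
and let $\mathsf E$ be their sum. Initially $\mathsf E\lesssim\sigma$. We assume $\mathsf E\le\sigma_1$ for a small fixed $\sigma_1$, and we show that $\mathsf E\lesssim\sigma$.

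\emph{Step 1: the characteristics.} On the front $\eta=\zeta(1+\cO(\mu))$. So $\zeta$ stays close to $\delta$, and $\mu\lesssim\sigma e^{-\nu\tau}$. Put $V_\flat=-uR/(r|\dot R|)$ and $C_\flat=cR/(r|\dot R|)$. Then
\[
T=C_\flat^{-1}\big(\partial_\tau+(1-V_\flat)\partial_z\big).
\]
At fixed $\tau$, integrate the equation for $DK$ in \eqref{K} from the front, using \eqref{RH}. Then integrate $D\ln c=\kappa$, $Du=-2\e cU$ and $D\ln\rho=2\e(P-S)$. This shows that
\begin{equation}\label{close}
\|(K,\rho,V_\flat,C_\flat)-(\bar K,\bar\rho,V,C)\|_{C^1[0,z_1]}+|\zeta-\delta|\lesssim(\mathsf E+\sigma)e^{-\nu\tau},
\end{equation}
where the profile is now regarded as a function of $z$.

The characteristic speeds are therefore close to those of the profile. A backward incoming characteristic stays in $[0,z_1]$ until $\tau=0$. A backward particle path or outgoing characteristic reaches the front or the initial line. It does so in a time bounded as for the profile, up to a small error, and $\tau$ changes by a bounded amount along the way. So the weight $e^{\nu\tau}$ alters the estimates below by factors $1+\cO(\nu)$. For small $\nu$ and $\sigma_1$, the strict inequalities absorb all these errors.

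\emph{Step 2: the outgoing waves.} Write $\mathsf e$ for any quantity of size $\cO(\sigma+\mathsf E^2)$. Since $T\hat\eta=0$, \eqref{bc} gives $\mathsf H\le\eta_0\mathsf X+\mathsf e$, up to the small factors just mentioned. By \eqref{alg}, $e^{\nu\tau}|\hat S|\le s_0\mathsf X+\mathsf e$ in the same sense.

Let $\mathsf M=\max(\mathsf N/\sn,\mathsf Y/\sy)$. Integrate the equation of Lemma \ref{outgoing} along outgoing characteristics, and \eqref{eqN} along particle paths, with the boundary values \eqref{bc}. By \eqref{g1} and \eqref{g2}, there is $\vartheta<1$ with
\[
\mathsf M\le\vartheta\max(\mathsf X,\mathsf M)+\mathsf e .
\]
Hence $\mathsf N\le\sn\mathsf X+\mathsf e$ and $\mathsf Y\le\sy\mathsf X+\mathsf e$.

\emph{Step 3: the incoming wave.} Multiply \eqref{eqX} by $e^{\nu\tau}$, and integrate along incoming characteristics from $\tau=0$. The damping rate is at least $\inf d-\cO(\nu)$. By \eqref{alg} and Step 2, the forcing is bounded by $\mathsf X$ times the left side of \eqref{g3}, plus $\mathsf e$. Thus $\mathsf X\le\vartheta'\mathsf X+\mathsf e$ for some $\vartheta'<1$. It follows that $\mathsf E\lesssim\sigma+\mathsf E^2$, and so $\mathsf E\lesssim\sigma$.

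\emph{Step 4: the region $z_1\le z\le z_*$.} By \eqref{grad}, each component of $\Phi=(\rho,N,C_\flat,I,O,S)$ satisfies an equation
\[
(\partial_\tau+\lambda_i(\Phi)\partial_z)\Phi_i=f_i(\Phi,\zeta),\qquad \lambda_i\in\{1-V_\flat,\ 1-V_\flat\pm C_\flat\},
\]
with $f_i$ smooth and $V_\flat=MC_\flat$. The profile $\bar\Phi(z)$ solves the same system with $\zeta=\delta$. While $\Psi=\Phi-\bar\Phi$ is small, all the speeds exceed some $c_0>0$, and
\[
|(\partial_\tau+\lambda_i\partial_z)\Psi_i|\lesssim|\Psi|+|\zeta-\delta| .
\]
The weighted unknown $e^{\nu\tau-\Lambda z}\Psi_i$ gains a damping rate $\Lambda c_0-\nu$. For large $\Lambda$ this dominates the coupling. The initial values and the values at $z_1$ are controlled by the data and by \eqref{close}. Integration along characteristics gives $|\Psi|\lesssim\sigma e^{-\nu\tau}$.

\emph{Step 5: conclusion.} For small $\sigma_0$, continuity and the local theory extend the solution and these bounds to all $\tau\ge0$. This proves \eqref{decay} with $\nu_0=m\nu$. Integrating $\zeta=\delta+\cO(\sigma e^{-\nu\tau})$ gives
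\[
|\dot R|=AR^{1-\lambda}\big(1+\cO(\sigma R^{\nu_0})\big),\qquad A=1+\cO(\sigma).
\]
One more integration gives the finite time $t_*$ and the formula for $R(t)$.
\end{proof}

\subsection{Existence of the wave}
\begin{proof}[Proof of Proposition \ref{exist}]
Let $\mathcal K$ be the set of measurable functions $\phi:[\xi_0,1]\to[0,1]$. It is convex and weak-$*$ compact. Given $\phi\in\mathcal K$, solve
\[
\frac{dN}{d\xi}=-\phi(\xi)\frac N{\xi+4\e N},\qquad N(\xi_0)=N_0 .
\]
Then $N$ is nonincreasing and $N(\xi+M)$ is nondecreasing. Put $N_s=N(1)$, and define $\delta$, $\beta$, and the expressions $N',\xi',E$ by \eqref{ode}--\eqref{NE}.

The bounds (a)--(f) hold. By (c), $\beta=(1-MN_s)\chi/(\xi+M)$. If $\beta\ge0$, then $\beta\le(1-\e N)/\xi$. If $\beta<0$, then $\e>1/2$ and $\beta\ge-1/3$. So \eqref{claim} gives $N'<0$ and $E>0$, and \eqref{xi} holds. Since $(\xi+M)E=(\xi+2M)N'+N\xi'$, the function
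\[
\tilde\phi=-\frac{(\xi+2M)N'}{N\xi'}
\]
belongs to $\mathcal K$.

Weak-$*$ convergence of $\phi$ implies uniform convergence of $N$, and hence pointwise convergence of $\tilde\phi$ on $[\xi_0,1)$. By the Schauder--Tychonoff theorem there is a fixed point. It solves \eqref{ode} with $dz=d\xi/\xi'$, and it reaches $\xi=1$ at a finite $z_s$. The functions $V$ and $C$ decrease, because $G>0$ and $\kappa<k$.

It remains to cross the sonic point. Fix $\delta$, and express $O$ and $S$ through $(\xi,N)$. With the new time $dl=dz/(1-\xi)$, the triple $(\xi,N,X)$ solves the analytic system
\[
\frac{d\xi}{dl}=(1-\xi)\xi',\qquad \frac{dN}{dl}=(1-\xi)N',\qquad \frac{dX}{dl}=-F .
\]
As $l\to\infty$ we have $(\xi,N)\to(1,N_s)$. Meanwhile $X$ stays in the interval of Table \ref{t1}, on which $-F_X=d>0$ by Step 1 of the proof of Proposition \ref{gain}. Hence $X$ converges to the unique zero of $F$ in that interval.

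The limit lies on the curve of equilibria $\{\xi=1,\ F=0\}$, whose transverse eigenvalues are $-\xi'<0$ and $d>0$. This curve is normally hyperbolic, so the orbit lies on the one-dimensional stable manifold of its limit. That manifold is analytic and transverse to $\{\xi=1\}$. Thus $N$ and $X$ extend analytically through $\xi=1$. The relation $\cX=0$ persists by analytic continuation, and $\xi'>0$. This gives the required profile.
\end{proof}

\section{Singularity formation on the sonic line}

\subsection{Setup}
Consider a $C^1$ solution of the form \eqref{ansatz}. Its sonic line is an incoming characteristic along which $N,W,S,X$ are constant. Hence $F=0$ there. Freezing $N,W,S$ at their sonic values, we may write
\[
F=\frac{1+\e}2(X-X_-)(X-X_+),\qquad X_-\le X_+ .
\]
By \eqref{ode}, $\partial\xi'/\partial X=-(1+\e)/2$ at $\xi=1$. So $X_-$ gives the faster approach to the sonic point. A Guderley profile with $\gamma\ge5/3$ has $F_X=-d<0$. It therefore lies on the root $X_-$, and $X_+-X_-=2d/(1+\e)>0.8$ by Table \ref{t2}.

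\subsection{The Riccati equation}
\begin{proof}[Proof of Theorem \ref{blow}]
Suppose that the solution stays continuous and piecewise $C^1$ behind the front until the collapse. No characteristic enters the region between the front and the sonic line through that line. By uniqueness, the solution in this region is the self-similar one.

The function $N$ is continuous across the sonic line. So are the tangential derivatives $(T-D)\pi=W$ and $(T-D)\varsigma=-S$. On the line $T-D=C(x_s)^{-1}\partial_\tau$. The exterior trace of $X$ therefore satisfies
\[
\frac{dX}{d\tau}=\frac{(1+\e)C(x_s)}2(X-X_-)(X-X_+)\ge\frac{(1+\e)C(x_s)}2(X-X_+)^2 .
\]
Since $X>X_+$ initially, this trace becomes infinite at a finite $\tau$, when the shock radius is still positive. This is a contradiction. If the profile itself has $X(x_s)=X_+$, any positive jump of $X$ suffices.
\end{proof}

\end{document}
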